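# Hilbert's fourth problem for Riemannian geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smooth Finsler metrics, reversible or not, that have the same unparametrized geodesics as a given Riemannian metric of dimension at least three. The classification is global for simply connected analytic manifolds, and local on a dense open set for smooth ones. In particular, we solve Hilbert's fourth problem for the complex, quaternionic and octonionic projective and hyperbolic spaces, even for continuous asymmetric distances.

## 1. Introduction

Hilbert's fourth problem asks for all metrics whose geodesics are straight lines. We replace the lines by the geodesics of a Riemannian manifold $(M,g)$. Throughout, $M$ is connected and has dimension $n\ge3$. In dimension two there is no local rigidity [4].

### Previous results

- For constant curvature, the reversible problem was solved by Busemann, Pogorelov and Szabó [14, 17].
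- Álvarez Paiva and Barbosa Gomes [3] solved it for $C^2$ metrics on compact flat manifolds, and for reversible $C^2$ metrics on compact symmetric spaces of rank greater than one. They describe the rank-one case as "completely open except in the case of spheres and their quotients"; see also Problem 11 of [1].
- Álvarez Paiva [2] reduced the smooth compact rank-one problem to the reversible one. He also proved rigidity of reversible metrics whose geodesic flow has no nontrivial continuous integral. For finite-volume hyperbolic manifolds he removed reversibility in dimensions two and three.
- For general $g$, there are results when the second metric is assumed to be Riemannian (Levi-Civita [12], Sinyukov [16]) or Berwald (Szabó [18], Matveev [13]).

We make no such assumption on the second metric.

### New results

A *Lagrangian* is a smooth, positively 1-homogeneous function on $TM\setminus0$. It is *projective* if every $g$-geodesic is an extremal. A Finsler metric, meaning a positive, strongly convex Lagrangian, has the oriented geodesics of $g$ exactly when it is projective.

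Let $SM$ be the unit sphere bundle. For a function $f$ on $SM$, let $\nabla_Yf(u)$ be its derivative as $u$ is parallel transported in the direction $Y$. Call $f$ *parallel* if $\nabla f=0$. Define the algebra
$$\mathcal A(M)=\{f\in C^\infty(SM):\ \nabla_Yf(u)=0\text{ whenever }Y\perp u\}.$$

**Theorem A.** Put $k(t)=|t|+t\log|t|$. The projective Lagrangians are exactly
$$F(y)=\int_{S_xM}k(\langle u,y\rangle)f(u)\,du+\beta(y),\qquad y\in T_xM,\tag{1}$$
where $\beta$ is a closed 1-form, $f\in\mathcal A(M)$, and $\int_{S_xM}uf(u)\,du=0$ for all $x$. The pair $(f,\beta)$ is unique. Every positive even $f\in\mathcal A(M)$, with $\beta=0$, gives a reversible Finsler metric.

As in Pogorelov's solution, the Finsler metrics are singled out in (1) by the inequalities of positivity and convexity. It remains to find $\mathcal A(M)$. There are two sources of elements.

*Sinyukov tensors.* These are the symmetric tensors $L$ satisfying
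$$(\nabla_ZL)(Y,Y)=2\lambda(Y)\langle Y,Z\rangle$$
for some 1-form $\lambda$. Equivalently, $q_L(u)=L(u,u)$ lies in $\mathcal A(M)$. We call $L$ *nontrivial* if it is not a constant multiple of $g$. Locally, nontrivial tensors exist exactly when a nonproportional Riemannian metric shares the geodesics of $g$, and Levi-Civita gave their normal form [12, 16]. Put
$$\mathcal A_L=\{f\in C^\infty(SM):df\wedge dq_L=0\}.$$

*Holonomy.* For $\kappa\in\mathbb R$, give $E=TM\oplus\mathbb R$ the connection
$$D_Z(\xi,s)=(\nabla_Z\xi+\kappa sZ,\ Zs-\langle\xi,Z\rangle).$$
It preserves $Q=|\xi|^2+\kappa s^2$. A *leaf* is the immersed submanifold formed by all parallel translates of one vector. Identify $SM$ with $\{Q=1,\ s=0\}$. Let $\mathcal A_\kappa$ consist of the smooth functions that are locally constant on the intersection of $SM$ with each leaf. When $g$ has constant curvature $\kappa$, these are Busemann's densities on the space of hyperplanes.

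**Theorem B (classification).** If $(M,g)$ is analytic and simply connected, then $\mathcal A(M)$ equals $\mathbb R$, or $\mathcal A_L$ for a nontrivial Sinyukov tensor $L$, or $\mathcal A_\kappa$ for some $\kappa$. If $g$ is only smooth, the same holds on all sufficiently small balls about each point of a dense open set.

The functions $f$ and $F$ are never assumed analytic.

**Theorem C (symmetric spaces).**

(a) Let $g$ be locally symmetric and not of constant curvature. The projective Lagrangians are exactly the sums $F_0+\beta$ with $F_0$ parallel and $\beta$ closed. In rank one, $F_0=c|y|$ with $c$ constant.

(b) Let $X$ be $\mathbb CP^m$ or $\mathbb HP^m$ with $m\ge2$, or $\mathbb OP^2$, or the noncompact dual of one of these. Let $\Omega$ be $X$ or a strongly convex open ball in $X$. Suppose that $d:\Omega\times\Omega\to\mathbb R$ is continuous and satisfies $d(x,z)\le d(x,y)+d(y,z)$, with equality whenever $y$ lies on a $g$-minimizing segment from $x$ to $z$. Then
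$$d(x,y)=c\,d_g(x,y)+h(y)-h(x)$$
for a constant $c$ and a continuous function $h$.

This settles the rank-one problem. For smooth metrics in higher rank, it removes both compactness and reversibility from the result of [3].

**Theorem D (rigidity criterion).** Let $(M,g)$ be analytic and simply connected. The following are equivalent.

1. Some Finsler metric with the geodesics of $g$ is not of the form $c|y|+dh$.
2. The metric $g$ has a nontrivial Sinyukov tensor, or is locally symmetric of rank at least two.

In that case the reversible Finsler metrics with these geodesics span an infinite-dimensional space.

**Theorem E (closed manifolds).** Let $M$ be closed.

(a) If $g$ has nonpositive sectional curvature, every projective Lagrangian is a parallel one plus a closed 1-form.

(b) If $g$ is analytic and not of constant positive curvature, then either the same conclusion holds, or $\mathcal A(\widetilde M)=\mathcal A_L$ for a nonparallel Sinyukov tensor $L$ on the universal cover.

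### Method

Our argument resembles the strategy of Do and Prince [7] for the inverse problem of the calculus of variations. There one differentiates the closure condition on the Cartan 2-form, imposes the curvature constraints that appear, and repeats until the system closes. Their organizing principle is that non-integrability of the underlying distributions decides how many solutions survive.

Their main results assume a Jacobi endomorphism with distinct eigenvalues, which fails for the rank-one spaces above. We first apply the transform (1), whose even part is the Busemann–Pogorelov cosine transform. It turns the closure condition into the search for first integrals of a single distribution on $SM$. A reciprocity lemma (Lemma 1) then lets us carry a similar differentiation process to its end for every $g$.

The constant $\kappa$ and the connection $D$ have counterparts in the theory of Riemannian metrics with many Sinyukov tensors [5, 10]. Our use of the Berger–Simons theorem follows Szabó [18].

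## 2. Proof of Theorem A

Write $\partial$ for differentiation along the fibres. It commutes with $\nabla$. The Euler–Lagrange equation along the geodesics is $y^a\nabla_a\partial_bF=\nabla_bF$. Differentiating in $y$ and skew-symmetrizing gives the Hamel–Rapcsák equation
$$\nabla_a\partial_bF=\nabla_b\partial_aF.\tag{2}$$
Conversely, contracting (2) with $y^a$ returns the Euler–Lagrange equation.

By the classical Funk–Hecke formula, the kernel $|\langle u,y\rangle|^\alpha(\operatorname{sgn}\langle u,y\rangle)^m$, for $\alpha>-1$, acts on spherical harmonics of degree $m$ by
$$\mu_m(\alpha)=\frac{2^{1-\alpha}\pi^{n/2}\,\Gamma(\alpha+1)}{\Gamma\left(\frac{\alpha-m+2}2\right)\Gamma\left(\frac{\alpha+m+n}2\right)}.$$
Thus $k$ has multipliers $\mu_m(1)$ for even $m$ and $\mu_m'(1)$ for odd $m\ge3$. Its derivative $k'=\operatorname{sgn}t+\log|t|+1$ has multipliers $\mu_m(0)$ for odd $m$ and $\mu_m'(0)$ for even $m\ge2$. All these numbers are nonzero, because the zeros of $1/\Gamma$ are the nonpositive integers and are simple.

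By Stirling's formula, the multipliers of $k$ are comparable in absolute value to $m^{-(n+2)/2}$. So $k$ defines a topological automorphism of the space of smooth functions on the sphere with no harmonic of degree one.

For such $f$, the integral in (1) is 1-homogeneous, since $k(rt)=rk(t)+rt\log r$ for $r>0$. Using local orthonormal frames, we conclude that every Lagrangian has a unique expression (1) with $f,\beta$ smooth and $\int uf\,du=0$.

Parallel transport is isometric, so
$$\nabla_a\partial_bF-\nabla_b\partial_aF=\int k'(\langle u,y\rangle)(\nabla f\wedge u)_{ab}\,du+(d\beta)_{ab}.$$
If this vanishes, then $\nabla f\wedge u$ has no harmonics of positive degree. On each fibre it is therefore a constant bivector divisible by every $u$. Such a bivector is zero, since $n\ge3$. Hence $f\in\mathcal A(M)$ and $d\beta=0$. The converse follows from the same formula.

For positive even $f$ and $\beta=0$, the function $F$ is positive and even. Its Hessian at a unit vector $y$ is $2\int_{u\perp y}(u\otimes u)f\,du$, which is positive definite on $y^\perp$. ∎

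## 3. Curvature constraints and Theorem C

Identify vectors with covectors. Let $\mathcal R$ be the curvature operator on $\Lambda^2TM$, normalized to be the identity on the unit sphere. From now on $\partial$ denotes the gradient along the fibres of $SM$. Let $d^\nabla$ be the skew-symmetrized horizontal derivative. The Ricci identity for a function $h$ on $SM$ is
$$d^\nabla\nabla h=\mathcal R(u\wedge\partial h).\tag{3}$$

For $f\in\mathcal A(M)$ write
$$\nabla f=\psi u,\qquad w=\partial f,\qquad p=\partial\psi.$$
Applying $\partial$ to $\nabla_Zf=\psi\langle u,Z\rangle$, and applying (3) to $f$, we obtain
$$\nabla_Zw=\psi\,(Z-\langle u,Z\rangle u)+\langle u,Z\rangle p,\tag{4}$$
$$\mathcal R(u\wedge w)=\nabla\psi\wedge u,\qquad\text{hence}\qquad u\wedge\mathcal R(u\wedge w)=0.\tag{5}$$
By (4), if $f$ is constant on every fibre, then $\psi=0$ and $f$ is constant.

**Proof of C(a).** Differentiate the last equation of (5) in a direction $Y\perp u$. Since $\nabla\mathcal R=0$, equation (4) gives
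$$\psi\;u\wedge\mathcal R(u\wedge Y)=0.$$
Suppose $\psi\ne0$ somewhere on $S_xM$. Then the polynomial $u\wedge\mathcal R_x(u\wedge Y)$ vanishes identically. Exchanging $u$ and $Y$, we see that $\mathcal R_x(u\wedge Y)$ is divisible by both vectors. So every decomposable bivector is an eigenvector.

The eigenvalue is continuous on the connected Grassmannian and takes finitely many values. Thus the curvature is constant at $x$, and hence everywhere, a contradiction.

Therefore $f$ is parallel, and so is the integral in (1). Conversely, parallel Lagrangians satisfy (2). In rank one the local holonomy is transitive on the unit sphere, so $f$ is constant. ∎

**Proof of C(b).** We smooth by convolution, following Pogorelov. The isometry group of $X$ is transitive on $SX$ and commutes with the geodesic flow $\phi_t$. Take a smooth nonnegative approximate identity $\rho_\varepsilon$ on this group. Near the closure of a small strongly convex ball $B\Subset\Omega$, set
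$$d_\varepsilon(x,y)=\int\rho_\varepsilon(\gamma)\,d(\gamma x,\gamma y)\,d\gamma.$$
This function satisfies the same hypotheses as $d$.

For $v\in S_xX$ and small $t\ge0$, put $\ell(v,t)=d_\varepsilon(x,\exp tv)$. By transitivity, derivatives in $v$ can be transferred to $\rho_\varepsilon$. So they all exist and are continuous in $(v,t)$. Moreover,
$$\ell(v,t+s)=\ell(v,t)+\ell(\phi_tv,s).$$
Choose a smooth $\chi$ of integral one supported in $(\delta,2\delta)$, with $\delta$ small. For $0\le t<\delta$,
$$\ell(v,t)=\int\chi(r)\ell(v,r)\,dr-\int\chi(s+t)\ell(\phi_tv,s)\,ds.$$
Hence $\ell$ is smooth up to $t=0$.

Extend $F(v)=\partial_t\ell(v,0)$ to a Lagrangian. Then $d_\varepsilon(x,\exp y)=F(y)+O(|y|^2)$ locally uniformly. By the triangle inequality, the $F$-length of a regular curve in $B$ is at least the $d_\varepsilon$-distance between its ends. Equality holds for geodesics, so $F$ is projective. By (a), on $B$,
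$$d_\varepsilon(x,y)=c_\varepsilon d_g(x,y)+h_\varepsilon(y)-h_\varepsilon(x).$$

The symmetric and skew parts converge separately as $\varepsilon\to0$, which proves the formula on $B$. On overlapping balls the constants $c$ agree and the functions $h$ differ by constants. Since $\Omega$ is simply connected, we can choose $h$ globally. Additivity along minimizing segments finishes the proof. ∎

## 4. The algebraic constraint

We now solve (5) at a point. Let $V$ be a Euclidean space of dimension $n\ge3$. *Generic* means outside the zero set of a nonzero polynomial.

A *field* is a homogeneous polynomial map $b:V\to V$ with $u\wedge b(u)\not\equiv0$. We use two observations.

- Suppose subspaces $N_u\ni u$ are defined by linear equations whose coefficients are homogeneous polynomials in $u$ of a fixed degree. If $\dim N_u\ge2$ on a nonempty open set, Cramer's rule gives a field with $b(u)\in N_u$ for all $u$.
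- Call $u$ *good* for $b$ if $\langle u,b(v)\rangle\ne0$ for some, hence for generic, $v\in u^\perp$. Good vectors form a dense open set. Indeed, $\langle u,b(v)\rangle$ is a nonzero analytic function on the connected manifold of orthonormal pairs.

**Lemma 1 (reciprocity).** Let $b$ be a field and $G$ a nonzero polynomial. Suppose that, for all $v$ in a nonempty open set,
$$u\perp v,\quad u\perp b(v)\quad\Longrightarrow\quad G(u)\langle b(u),v\rangle=0.$$
Then $\operatorname{span}(u,b(u))=\operatorname{span}(u,Au)$ for generic $u$, where $A$ is a nonscalar linear map that is symmetric or skew.

*Proof.* The bigraded domain $O=\mathbb R[u,v]/(\langle u,v\rangle)$ has unique factorization. This follows from Nagata's criterion: $u_1$ is prime because $n\ge3$, and $O[1/u_1]$ is a localized polynomial ring.

Let $*$ exchange $u$ and $v$, and put $a=\langle b(v),u\rangle\in O\setminus0$. Since $a$ has degree one in $u$, it factors as $a=c(v)\rho$, where $\rho$ is a bihomogeneous prime of degree one in $u$.

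Regard $G(u)a^*$ as a polynomial in $u$ over $\mathbb R(v)$. By hypothesis it vanishes on the common kernel of the independent linear forms $\langle v,u\rangle$ and $\langle b(v),u\rangle$. So it lies in the ideal they generate. Clearing denominators, $a$ divides $h(v)G(u)a^*$ in $O$ for some $h\ne0$. Hence $\rho$ divides $G(u)a^*$, and so has degree at most one in $v$.

If that degree is zero, then $\rho=\langle e,u\rangle$ and $b(v)\equiv c(v)e\pmod v$. Take $A=e\otimes e$.

Otherwise $\rho=\langle Av,u\rangle$ and $b(v)\equiv c(v)Av\pmod v$. Now $\rho$ divides $G(u)c(u)\rho^*$, so $\rho^*=\pm\rho$. Thus $A\mp A^T$ is scalar. After subtracting a scalar, $A$ is symmetric or skew. ∎

Let $\mathcal R$ be a symmetric operator on $\Lambda^2V$, and put
$$N_u=\{y:u\wedge\mathcal R(u\wedge y)=0\}.$$
We say that **$(P_\kappa)$ holds** if for every $u\ne0$ there is a $y$ with
$$u\wedge y\ne0,\qquad \mathcal R(u\wedge y)=\kappa\,u\wedge y.$$
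This means that $y\mapsto(\mathcal R-\kappa)(u\wedge y)$ has rank at most $n-2$. It therefore suffices to check it for an open set of $u$.

**Lemma 2.** If $(P_\kappa)$ holds, then $\operatorname{Im}(\mathcal R-\kappa)\cap(u\wedge V)=0$ for a dense set of $u$.

*Proof.* Choose a field with $v\wedge b(v)\in\ker(\mathcal R-\kappa)$. If $u\wedge y$ lies in the image, then for $v\perp u$,
$$0=\langle u\wedge y,v\wedge b(v)\rangle=-\langle u,b(v)\rangle\langle y,v\rangle.$$
For good $u$ this forces $u\wedge y=0$. ∎

**Lemma 3.** Suppose $\dim N_u\ge2$ on a nonempty open set and $(P_\kappa)$ fails for every $\kappa$. Then $N_u=\operatorname{span}(u,Au)$ for a dense set of $u$, where $A$ is nonscalar and symmetric or skew.

*Proof.* Choose a field $b(u)\in N_u$. Write $\mathcal R(u\wedge b(u))=u\wedge z(u)$, with $z(u)\perp u$ rational in $u$.

If $u\wedge b\wedge z\equiv0$, then $u\wedge b(u)$ is an eigenvector wherever it is nonzero. One eigenvalue $\kappa$ then occurs on an open set, giving $(P_\kappa)$. So $u,b(u),z(u)$ are generically independent.

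If $\mathcal R(u\wedge y)=u\wedge y'$ and $v\perp u$, pairing with $v\wedge b(v)$ and using the symmetry of $\mathcal R$ gives
$$\langle u,b(v)\rangle\langle y',v\rangle=\langle u,z(v)\rangle\langle y,v\rangle.\tag{6}$$
Take $y=b(u)$ and $v$ generic. The linear form $\langle\cdot,z(v)\rangle$ is nonzero on $\{v,b(v)\}^\perp$. So (6) shows that $\langle b(u),v\rangle=0$ on that subspace, and Lemma 1 applies.

Finally, let $u$ be good, with $u,b(u),z(u)$ independent, and let $y\in N_u$. Comparing (6) for $y$ and for $b(u)$ gives
$$\langle y',v\rangle\langle b(u),v\rangle=\langle z(u),v\rangle\langle y,v\rangle\qquad(v\in u^\perp).$$
The linear form $\langle b(u),\cdot\rangle$ on $u^\perp$ does not divide $\langle z(u),\cdot\rangle$, so it divides $\langle y,\cdot\rangle$. Hence $N_u=\operatorname{span}(u,b(u))$. ∎

## 5. Proof of Theorem B

A *solution* will mean an element of $\mathcal A(W)$ for some open $W\subset M$. Wherever $(P_\kappa)$ holds, (5) and Lemma 2 show that every solution satisfies
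$$\mathcal R(u\wedge w)=\kappa\,u\wedge w.\tag{7}$$
In particular, suppose some solution is nonconstant on every fibre over $W$, and $(P_{\kappa(x)})$ holds at every $x\in W$. Then $\kappa$ is a smooth function.

Call $x$ *quadratic* if there is a nonscalar symmetric $A$ on $T_xM$ such that every solution defined near $x$ satisfies
$$u\wedge Au\wedge w(u)=0\quad\text{on }S_xM.\tag{8}$$

**Lemma 4.** Suppose some solution is nonconstant on $S_xM$. Then $x$ is quadratic in each of the following cases.

(i) $(P_\kappa)$ fails at $x$ for every $\kappa$.

(ii) $(P_\kappa)$ holds near $x$ for a function $\kappa$ with $d\kappa_x\ne0$.

*Proof.* Put $V=T_xM$. It suffices to obtain (8) with $A$ nonscalar and either symmetric or skew, because the skew case is impossible.

To see this, suppose $A\ne0$ is skew. Extend a solution $f$ that is nonconstant on $S_xM$ to $V\setminus0$ with degree zero. By (8), $df$ is a multiple of $\theta=\langle Au,du\rangle$ wherever $Au\neq0$. So $\theta\wedge d\theta=0$ on an open set, which forces $A$ to have rank two. Then $f$ is constant on every open half-hyperplane bounded by $\ker A$. Since $\ker A\ne0$, continuity makes $f$ constant, a contradiction.

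Case (i) now follows from (5) and Lemma 3.

In case (ii), put $e=\nabla\kappa(x)$ and $\mathcal R'=\mathcal R_x-\kappa(x)$, and take any solution. By (5) and (7), $\nabla\psi=-\kappa w+\chi u$ for some function $\chi$. By (4), $d^\nabla w=u\wedge p$. Applying (3) to $\psi$ therefore gives
$$\mathcal R'(u\wedge p)\equiv-e\wedge w\pmod{u\wedge V}.$$

Let $\mathfrak k\subset\mathfrak{so}(V)=\Lambda^2V$ be the Lie algebra generated by $\operatorname{Im}\mathcal R'$, and let $K$ be its connected group. Define
$$\nu_u=\{y:u\wedge y\perp\mathfrak k\},\qquad V_0=\operatorname{span}(Ke).$$
By (7), the linear vector fields in $\operatorname{Im}\mathcal R'$ annihilate $f|_{S_xM}$. So this function is $K$-invariant, and $w(u)\in\nu_u$.

Apply $\gamma\in K$ to the last congruence at $\gamma^{-1}u$. With $\mathcal R_\gamma=\gamma\mathcal R'\gamma^{-1}$ and $p_\gamma=\gamma p(\gamma^{-1}u)$, we get
$$\mathcal R_\gamma(u\wedge p_\gamma)\equiv-\gamma e\wedge w(u)\pmod{u\wedge V}.\tag{9}$$
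Each $\mathcal R_\gamma$ is an algebraic curvature operator with image in $\mathfrak k$.

Suppose $w=w(u)\ne0$, and let $y\in\nu_u$ be orthogonal to $u$ and $w$. Then $\mathcal R_\gamma$ kills $u\wedge w$ and $u\wedge y$. The first Bianchi identity gives $\langle\mathcal R_\gamma(u\wedge p_\gamma),w\wedge y\rangle=0$. Pairing (9) with $w\wedge y$ now yields $\langle\gamma e,y\rangle=0$. Thus
$$\nu_u\cap\{u,w\}^\perp\subset V_0^\perp.\tag{10}$$

*Suppose $V_0\ne V$.* The orthogonal projection $\Pi$ onto $V_0$ is nonscalar. It commutes with $\mathfrak k$, so $\Pi u\in\nu_u$. By (10), the component of $\Pi u$ orthogonal to $u,w$ is also orthogonal to $\Pi u$, and hence is zero. So (8) holds with $A=\Pi$, which does not depend on the solution.

*Suppose $V_0=V$.* Use a solution that is nonconstant on $S_xM$. By (10), $\nu_u=\operatorname{span}(u,w(u))$ on an open set. So there is a field $b(u)\in\nu_u$ with $\nu_u=\operatorname{span}(u,b(u))$ generically. By (9),
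$$V\wedge b(u)\subset\mathfrak k+u\wedge V$$
on an open set. This is a rank condition on polynomial matrices, so it holds wherever some nonzero polynomial $G(u)$ does not vanish.

Let $v\wedge b(v)\ne0$, let $u\perp v,b(v)$, and suppose $G(u)\ne0$. Then $v\wedge b(v)$ is orthogonal to $\mathfrak k+u\wedge V$, and hence to $V\wedge b(u)$. This implies $\langle b(u),v\rangle=0$. Lemma 1 gives $\nu_u=\operatorname{span}(u,Au)$ generically. Every solution has $w(u)\in\nu_u$, so (8) follows. ∎

**Lemma 5.** Suppose every point of $W$ is quadratic and some $f\in\mathcal A(W)$ is nonconstant on every fibre. After shrinking $W$, there is a nowhere scalar Sinyukov tensor $L$ such that $\mathcal A=\mathcal A_L$ on every open subset of $W$.

*Proof.* Put $q(u)=\langle Au,u\rangle$. If $t$ is not an eigenvalue of $A$, the form $q-t|u|^2$ is nondegenerate and hence irreducible. It therefore divides any polynomial vanishing on a nonempty open piece of its real zero cone away from the origin.

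First we choose $A$ smoothly. If a symmetric $A'$ also satisfies (8) for $f$, its quadratic form is constant on an open piece of such a level set of $q$ in the sphere. By the preceding remark, $A'\in\operatorname{span}(I,A)$. So the trace-free symmetric solutions of (8) form a line. This line is the kernel of the smoothly varying quadratic form
$$A'\mapsto\int_{S_xM}|u\wedge A'u\wedge w|^2\,du,$$
so it depends smoothly on $x$.

Work near a point of $SW$ where $w\ne0$ and the value of $q$ is not an eigenvalue of $A$. There $f=\varphi(x,q)$, with $\varphi(x,t)$ smooth and $\varphi_t\ne0$. Define
$$\theta_t=-\frac{d_x\varphi}{\varphi_t},\qquad\langle T(u),Y\rangle=\langle(\nabla_YA)u,u\rangle.$$

Fix $x$. Since $f$ is a solution, $u\wedge(T(u)-|u|^2\theta_t)$ vanishes on an open piece of the cone $q=t|u|^2$. It therefore equals $(q-t|u|^2)\,\omega_t(u)$, where $\omega_t$ is linear in $u$ and $u\wedge\omega_t(u)=0$. By exactness of the Koszul complex, $\omega_t(u)=u\wedge\eta_t$ for some vector $\eta_t$. Thus, for all $u$,
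$$u\wedge T(u)=u\wedge\big(|u|^2(\theta_t-t\eta_t)+q(u)\eta_t\big).\tag{11}$$

An identity $u\wedge(|u|^2a_1+q(u)a_2)=0$ forces $a_1=a_2=0$. Indeed, the second factor must vanish on the dense set $u\notin\operatorname{span}(a_1,a_2)$, and $q/|u|^2$ is nonconstant. Comparing (11) for different $t$, we conclude that $\eta_t=\eta$ and $\theta_t=\theta+t\eta$, where $\theta,\eta$ are smooth 1-forms independent of $t$.

The form $dt-\theta-t\eta=d\varphi/\varphi_t$ is integrable. The Frobenius condition, valid for an interval of $t$, gives
$$d\eta=0,\qquad d\theta=\eta\wedge\theta.$$
So locally there are functions $m>0$ and $m_0$ with $dm=-m\eta$ and $dm_0=-m\theta$. Put $L=mA+m_0I$. By (11), $u\wedge\nabla q_L=0$. Thus $L$ is a Sinyukov tensor.

Now let $f'$ be any solution, with associated quantities $w',\psi'$, and let $w_L,\psi_L$ be those of $q_L$. On the dense set where $w_L\ne0$, (8) gives $w'=\mu w_L$ for a smooth function $\mu$. Differentiate in a nonzero direction $Y\perp u,w_L$. By (4),
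$$\psi'Y=(\nabla_Y\mu)w_L+\mu\psi_LY.$$
Hence $\psi'=\mu\psi_L$ and $df'=\mu\,dq_L$. This proves $\mathcal A\subset\mathcal A_L$. The reverse inclusion holds because $dq_L\ne0$ on a dense set. ∎

For the last lemma, recall the *infinitesimal holonomy algebra* of a connection. It is spanned at a point by the curvature endomorphisms and their iterated covariant derivatives. Its dimension is locally constant on a dense open set. It equals the holonomy algebra if that dimension is constant, or if the connection is analytic [11, II.10].

**Lemma 6.** Suppose $(P_\kappa)$ holds on a connected open set $W$, with $\kappa$ constant. Suppose also that the infinitesimal holonomy algebra of $D|_W$ equals its holonomy algebra at every point. Then $\mathcal A(W)=\mathcal A_\kappa$.

*Proof.* Let $Z^H$ be the $D$-horizontal lift of $Z$. Then $Z^Hs=\langle\xi,Z\rangle$, so the leaves through $SW$ are transverse to $\{s=0\}$. At $s=0$ and for $Z\perp\xi$, the vector $Z^H$ is the Levi-Civita horizontal lift. Hence $\mathcal A_\kappa\subset\mathcal A(W)$.

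Conversely, take $f\in\mathcal A(W)$ and extend it with degree zero to $\Sigma=\{s=0,\ \xi\ne0\}$. Extend it further to a function $\Phi$ near $\Sigma$ by requiring $\xi^H\Phi=0$. This is possible because $\xi^H$ is transverse to $\Sigma$. Define $\alpha$ by $\langle\alpha,Z\rangle=Z^H\Phi$. Then $\alpha\perp\xi$, and $\alpha=0$ on $\Sigma$.

A direct computation gives the curvature of $D$:
$$R^D(Y,Z)(\xi,s)=\big(R(Y,Z)\xi-\kappa(\langle Z,\xi\rangle Y-\langle Y,\xi\rangle Z),\ 0\big).\tag{12}$$
Consequently the skew horizontal derivative of $\alpha$ satisfies
$$d^D\alpha=(\mathcal R-\kappa)(\xi\wedge\partial_\xi\Phi)\in\operatorname{Im}(\mathcal R-\kappa).$$

Suppose $\alpha=s^ja$, with $j\ge1$ and $a$ smooth. Then
$$d^D\alpha=s^{j-1}(j\,\xi\wedge a+s\,d^Da).$$
Fix $x$, divide by $s^{j-1}$, and let $s\to0$. We find $\xi\wedge a\in\operatorname{Im}(\mathcal R_x-\kappa)$ on $\Sigma$. Lemma 2 and $a\perp\xi$ give $a|_\Sigma=0$. By induction, $\alpha$ vanishes to infinite order on $\Sigma$.

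All horizontal lifts and their iterated brackets therefore annihilate $\Phi$ along $\Sigma$. By the holonomy hypothesis, they span the tangent spaces of the leaves. So $f\in\mathcal A_\kappa$. ∎

**Proof of Theorem B.** Suppose a connected open set $W$ carries a nonconstant solution. Shrink $W$ so that this solution is nonconstant on every fibre. By compactness, the set where some $(P_\kappa)$ holds is closed. After shrinking again, either this set is empty, or it is all of $W$ and $\kappa$ is constant or has nowhere vanishing differential. Lemmas 4 and 5 give the following alternative.

> $(\ast)$ On some nonempty open $W'\subset W$, either $(P_\kappa)$ holds with $\kappa$ constant, or $\mathcal A=\mathcal A_L$ on all open subsets of $W'$, for a nowhere scalar Sinyukov tensor $L$.

*Smooth case.* Take any nonempty open set. If all local solutions in it are locally constant, then $\mathcal A=\mathbb R$ on its balls. Otherwise apply $(\ast)$. In the first alternative, shrink until the infinitesimal holonomy has constant dimension and apply Lemma 6. Thus every nonempty open set contains one on all of whose balls the conclusion holds.

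*Analytic case.* If $(P_\kappa)$ holds on a nonempty open set with $\kappa$ constant, then it holds on $M$, since it is the vanishing of analytic minors. Lemma 6 gives $\mathcal A(M)=\mathcal A_\kappa$.

Otherwise, if $\mathcal A(M)\ne\mathbb R$, then $(\ast)$ produces a local nontrivial tensor $L$. Sinyukov tensors correspond to parallel sections of a linear connection built from $g$ and its curvature [8, 16]. That connection is analytic, so $L$ extends analytically to the simply connected manifold $M$. In particular $dq_L\ne0$ on a dense set, and $\mathcal A_L\subset\mathcal A(M)$.

Apply $(\ast)$ to $q_L$ on an arbitrary ball. Only the second alternative can occur, and there any two solutions have linearly dependent differentials. So each $f\in\mathcal A(M)$ satisfies $df\wedge dq_L=0$ over a dense set, and hence everywhere. ∎

## 6. Proofs of Theorems D and E

We use three published results.

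- **Berger–Simons [15].** An irreducible restricted Riemannian holonomy group is transitive on the unit sphere, unless the metric is locally symmetric of rank at least two.
- **Di Scala–Olmos [6].** The only connected Lie subgroup of $O(n,1)$ acting irreducibly is $SO_0(n,1)$.
- **Gallot [9].** If the Riemannian cone over a complete manifold has reducible restricted holonomy, then it is flat.

For $\kappa\ne0$, the map $(\xi,s)\mapsto\xi+\kappa s\,\partial_r$ identifies $D$ with the Levi-Civita connection of the cone $\kappa^{-1}dr^2+r^2g$ along $r=1$. The two connections have the same holonomy.

**Proof of Theorem D.** Assume statement 2. Then $\mathcal A(M)$ contains a nonconstant even function $f$. Take $q_L$, or the square of a homogeneous holonomy-invariant polynomial that is nonconstant on the sphere. Applying Theorem A to $\varphi\circ f$, for arbitrary smooth $\varphi>0$, gives statement 1 and the last assertion.

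Assume statement 1. Then $\mathcal A(M)\ne\mathbb R$. By Theorem B we may suppose $\mathcal A(M)=\mathcal A_\kappa$. The holonomy group $H$ of $D$ is connected. It is not transitive on $\{Q=1\}\subset E_x$, since otherwise $\mathcal A_\kappa=\mathbb R$.

It suffices to find a parallel quadratic form $B$ on $E$ that is not a multiple of $Q$. Its restriction to $SM$ is then $q_L$ for a Sinyukov tensor $L$. If $L=cg$, then $B-cQ$ vanishes on all leaves meeting $\{s=0,\ \xi\neq0\}$. These fill an open set, so $B=cQ$. Hence $L$ is nontrivial.

*Case $\kappa>0$.* The cone has $\operatorname{Ric}(\partial_r,\partial_r)=0$, so it is not an irreducible locally symmetric space. By Berger–Simons, $H$ is reducible. An invariant orthogonal projection gives $B$.

*Case $\kappa<0$.* By Di Scala–Olmos, $H$ preserves a proper nonzero subspace. If it is nondegenerate, use its orthogonal projection. Otherwise $H$ preserves a null line. This line is not contained in $\{s=0\}$, so by (12) the corresponding line bundle is flat. It has a nonzero parallel section $\sigma$, and we take $B=Q(\sigma,\cdot)^2$.

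*Case $\kappa=0$.* If $\operatorname{Hol}(g)$ is reducible, a parallel projection is already a nontrivial Sinyukov tensor. By Berger–Simons, we may therefore assume that $\operatorname{Hol}(g)$ is transitive on the sphere.

Elements of $H$ have the form $(\xi,s)\mapsto(\gamma\xi,\ s+\langle b,\xi\rangle)$. The kernel of the surjection $\mathfrak h\to\mathfrak{hol}(g)$ is an invariant subspace of $T_xM$. It is not all of $T_xM$, since $H$ would then be transitive on $\{Q=1\}$. So it is zero, and
$$0\to T_x^*M\to E_x^*\to\mathbb R\to0$$
is an exact sequence of modules over the compact Lie algebra $\mathfrak{hol}(g)$. Its Casimir operator is invertible on $T_x^*M$ and zero on $\mathbb R$, so the sequence splits. This gives a nonzero invariant linear form, and we take $B$ to be its square. ∎

**Proof of Theorem E.** Let $f\in\mathcal A(M)$. By (4) and (5), the horizontal lift of $\psi w$ has divergence
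$$\nabla_w\psi+(n-1)\psi^2=-\langle\mathcal R(u\wedge w),u\wedge w\rangle+(n-1)\psi^2$$
with respect to the Liouville measure. Integration gives the Pestov-type identity
$$(n-1)\int_{SM}\psi^2=\int_{SM}\langle\mathcal R(u\wedge w),u\wedge w\rangle.\tag{13}$$
In nonpositive curvature it follows that $\psi=0$. With Theorem A, this proves (a).

For (b), the proof of Theorem B shows that $\mathcal A(\widetilde M)$ is $\mathbb R$ or $\mathcal A_L$, unless $(P_\kappa)$ holds everywhere for a constant $\kappa$. If $L$ is parallel, so is every element of $\mathcal A_L$. If $(P_\kappa)$ holds with $\kappa\le0$, then (7) and (13) give $\psi=0$.

Finally, suppose $(P_\kappa)$ holds with $\kappa>0$ and $\mathcal A(\widetilde M)\ne\mathbb R$. As in the proof of Theorem D, the cone over $\widetilde M$ is reducible. By Gallot's theorem it is flat, so $g$ has constant curvature $\kappa$, which was excluded. ∎
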